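\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\sgn}{\mathrm{sgn}}

\title{Vanishing of bounded cohomology of matrix groups\\ over commutative rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $R$ be a commutative ring with identity, let $n\geq 3$, and let $E_n(R)$ be the elementary group. We prove that the bounded cohomology $H^q_b(E_n(R);V)$ vanishes for $q\leq n-2$ whenever $V$ is a unitary representation without non-zero invariant vectors. No finiteness condition is imposed on $R$. It follows that all finite index subgroups of $E_n(R)$ have the same real bounded cohomology in these degrees. When $R$ is an infinite integral domain and $V$ is mixing, for instance the regular representation, the vanishing continues past the rank, up to degree $(4n-5)/3$. Both theorems apply to the universal lattices $\SL_n(\mathbb{Z}[x_1,\ldots,x_k])$, in ranges that do not depend on $k$.
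\end{abstract}

\section{Introduction}

This article concerns the bounded cohomology of matrix groups over commutative rings, with coefficients in unitary representations. We obtain two vanishing theorems. The first holds below the rank, for every ring and every representation without invariant vectors. The second goes past the rank, for integral domains and mixing representations. We begin with the definitions and with what is known.

Let $\Gamma$ be a discrete group and $V$ a unitary representation of $\Gamma$. For a non-empty $\Gamma$-set $Y$, denote by $C^q(Y;V)$ the Banach space of bounded functions $Y^{q+1}\to V$. It carries the action $(\gamma f)(y)=\gamma f(\gamma^{-1}y)$ and the differential
\[
\delta f(y_0,\ldots,y_{q+1})=\sum_i(-1)^i f(y_0,\ldots,\widehat{y_i},\ldots,y_{q+1}).
\]
The bounded cohomology $H^q_b(\Gamma;V)$ is the cohomology of the complex of invariants $C^\bullet(\Gamma;V)^\Gamma$. Its vanishing is a rigidity property, and the regular representation $V=l^2(\Gamma)$ is of particular use in measured group theory (cf.\ \cite{mobook,ms}).

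For lattices of higher rank, the vanishing in degree two is due to Burger and Monod \cite{bm}. Monod \cite{mo07} proved that a lattice $\Gamma$ in $\SL_n$ over a local field has $H^q_b(\Gamma;V)=0$ for $q\leq n-1$ when $V^\Gamma=0$. He later extended the range to $q<2(n-1)$ and treated $S$-arithmetic groups \cite{mo10}. These proofs take place in an ambient locally compact group.

Now let $R$ be a commutative ring with identity. We write $e_{ij}(r)$ for the elementary matrices and $E_n(R)$ for the subgroup of $\GL_n(R)$ that they generate. For $n\geq3$ and $R=\mathbb{Z}[x_1,\ldots,x_k]$, the group $E_n(R)$ equals $\SL_n(R)$ by Suslin \cite{su} and is called a universal lattice. When $k\geq1$, no ambient group is available for Monod's argument. The problem is whether vanishing below the rank persists for these groups, and for commutative rings in general. To our knowledge this was open for $\mathbb{Z}[x]$ in every degree $q\geq3$. We prove the following.

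\begin{theorem}\label{main}
Let $R$ be any commutative ring and $n\geq3$. Let $V$ be a unitary representation of $E_n(R)$ without non-zero invariant vectors. Then
\[
H^q_b(E_n(R);V)=0\qquad\text{for each } q\in\{0,\ldots,n-2\}.
\]
\end{theorem}

The hypothesis on $V$ is needed in positive degrees as well, since the bounded Borel class \cite{bbi} restricts non-trivially to $H^3_b(\SL_n(\mathbb{Z}[i]);\mathbb{R})$.

\begin{corollary}\label{cor}
Let $R$ be a commutative ring, $n\geq 3$ and $q\leq n-2$.
\begin{enumerate}
\item[(i)] Suppose that $E_n(R)\leq\Gamma\leq\GL_n(R)$, e.g.\ $\Gamma=\SL_n(R)$ or $\GL_n(R)$. Then $H^q_b(\Gamma;V)=0$ for every unitary representation $V$ of $\Gamma$ with $V^{E_n(R)}=0$.
\item[(ii)] For every finite index subgroup $\Gamma$ of $E_n(R)$, the restriction $H^q_b(E_n(R);\mathbb{R})\to H^q_b(\Gamma;\mathbb{R})$ is an isomorphism.
\end{enumerate}
\end{corollary}

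The closest earlier result is due to Mimura \cite{mi}. For universal lattices with $n\geq4$ and coefficients without invariant vectors, he showed that the comparison map $H^2_b\to H^2$ is injective. Kastenholz and Sroka \cite{ks} proved stability of bounded cohomology with trivial coefficients, in a range depending on the stable rank of $R$. The range $q\leq n-2$ also occurs for $L^2$-Betti numbers, in the work of Bader--Furman--Sauer \cite{bfs} for infinite domains and of Ji--Ye \cite{jy} for infinite commutative rings.

Recall that a unitary representation is \emph{mixing} if its matrix coefficients vanish at infinity. The regular representation is an example. For such coefficients we can go further.

\begin{theorem}\label{main2}
Let $R$ be an infinite integral domain with field of fractions $K$, and let $n\geq3$. Let $\Gamma$ be a subgroup of $\GL_n(K)$ containing a finite index subgroup of $E_n(R)$. For every mixing representation $V$ of $\Gamma$,
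\[
H^q_b(\Gamma;V)=0\qquad\text{for each } q\leq \frac{4n-5}{3}.
\]
\end{theorem}

This range always includes the rank $n-1$, and it exceeds the rank for $n\geq5$. For lattices both of our ranges are contained in that of \cite{mo10}. We do not reach twice the rank for general rings.

Both proofs use the fact that the stabilizer of fewer than $n$ vectors contains a large abelian group of transvections. This is the mechanism of \cite{bfs,jy}, and the passage to finitely generated subrings is as in \cite{jy}. For Theorem \ref{main}, the difficulty is that these transvections may fix vectors of $V$. We split $V$ into two parts, in the spirit of Bekka's analysis of $\SL_n(\mathbb{Z})$ \cite{be07}. On one part, the transvections attached to random vectors fix almost nothing. The other part is a sum of representations with finite image. For Theorem \ref{main2} we use a bounded version of the Lee--Szczarba resolution of the Steinberg module \cite{ls}. The induction there is modelled on that of Ash--Putman--Sam \cite{aps}, and a form of double ergodicity replaces their use of torsion elements.

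\section{Bounded cochains}

We put $C^{-1}(Y;V)=V$, mapped by $\delta$ to the constant functions. A \emph{primitive} of a cochain $c$ is a cochain $b$ with $\delta b=c$. A family of complexes is \emph{uniformly exact} in degree $q$ if, for some constant $C$, every $q$-cocycle $c$ in any of them has a primitive of norm at most $C\|c\|$. The orthogonal projection onto the fixed space $V^T$ of a subgroup $T$ is denoted by $P_T$.

A bounded $V$-valued function can be integrated weakly against a mean, and this commutes with bounded operators on $V$. For means $\mu_0,\ldots,\mu_q$ on $Y$, we write $f(\mu_0,\ldots,\mu_q)$ for the iterated integral, taken from the last variable to the first. The formula for $\delta f$ remains valid for such arguments. A bounded net of cochains has a pointwise weak limit along any ultrafilter, and this limit commutes with $\delta$ and with the group action.

The first two lemmas are standard. We include the proofs because we need the constants.

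\begin{lemma}\label{htpy}
For each $q$ there is a constant $C_q$ with the following property. Let $\Psi$ be a $\Gamma$-equivariant chain endomorphism of $C^\bullet(Y;V)$ which is the identity in degree $-1$ and has norm at most $((j+1)!)^2$ in each degree $j$. Then for every invariant $q$-cocycle $c$, the cocycle $c-\Psi c$ has an invariant primitive of norm at most $C_q\|c\|$.
\end{lemma}

\begin{proof}
Put $k_yf=f(y,\cdot)$, so that $\delta k_y+k_y\delta=\mathrm{id}$. Starting from $h^0=0$, define recursively
\[
\Theta^j=\mathrm{id}-\Psi-\delta h^j,\qquad
h^{j+1}f(y_0,\ldots,y_j)=(\Theta^jk_{y_0}f)(y_0,\ldots,y_j).
\]
These maps are equivariant, with norms bounded in terms of $j$. We have $\Theta^0\delta=0$. If $\Theta^j\delta=0$, then $h^{j+1}\delta=\Theta^j$, and hence $\Theta^{j+1}\delta=\delta(\mathrm{id}-\Psi-\Theta^j)=0$. Therefore $\Theta^qc=h^{q+1}\delta c=0$, that is, $c-\Psi c=\delta h^qc$.
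\end{proof}

\begin{lemma}\label{stab}
Let $X$ be a non-empty $\Gamma$-set, and denote by $\Gamma_\sigma$ the pointwise stabilizer of a non-empty tuple $\sigma$ in $X$. Suppose that the complexes $C^\bullet(\Gamma;V)^{\Gamma_\sigma}$ are uniformly exact in degrees $1,\ldots,q$. Then for $j\leq q$, the group $H^j_b(\Gamma;V)$ is the $j$-th cohomology of the complex $(C^p(X;V)^\Gamma)_{p\geq0}$.
\end{lemma}

\begin{proof}
Consider the double complex $C^p(X;C^i(\Gamma;V))^\Gamma$ with $p,i\geq0$. In the $p$-direction it resolves $C^i(\Gamma;V)^\Gamma$. A contraction is given by inserting $g_0x$, where $x\in X$ is fixed and $g_0$ is the first group variable. In the $i$-direction it is the bounded product of the complexes $C^\bullet(\Gamma;V)^{\Gamma_\sigma}$ over the orbits of $X^{p+1}$. The cohomology in this direction is $C^p(X;V)^\Gamma$ for $i=0$ and zero for $1\leq i\leq q$. Comparing the two spectral sequences gives the lemma.
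\end{proof}

Let $y=(y_0,\ldots,y_q)$ be a tuple and $\pi$ a permutation of $\{0,\ldots,q\}$. Denote by $y^{\pi,j}$ the subsequence of $y$ with indices in $\{\pi(0),\ldots,\pi(j)\}$. The barycentric subdivision
\begin{equation}\label{sd}
y\longmapsto\sum_\pi\sgn(\pi)\,(y^{\pi,0},\ldots,y^{\pi,q})
\end{equation}
commutes with the simplicial boundary.

Elements of $R^n$ are columns, and $e_1,\ldots,e_n$ is the standard basis with dual basis $e_1^*,\ldots,e_n^*$. We write $\{x_0,\ldots,x_q\}^\perp$ for the module of rows $\varphi$ with $\varphi x_j=0$ for all $j$.

\begin{lemma}\label{subdiv}
Let $\Gamma\leq\GL_n(R)$. Let $Z$ be a non-empty $\Gamma$-set, $Y$ a free $\Gamma$-set, and $x:Y\to R^n$ an equivariant map. For $y\in Y^{q+1}$ put $x_i=x(y_i)$ and
\[
T_i(y)=\Gamma\cap\bigl(1+x_i\{x_0,\ldots,x_q\}^\perp\bigr).
\]
There is an equivariant chain map $\Phi:C^\bullet(Z;V)\to C^\bullet(Y;V)$, equal to the identity in degree $-1$ and of norm at most $(q+1)!$ in degree $q$, such that for every invariant $f$,
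\[
\Phi f(y)=\xi_0+\cdots+\xi_q\qquad\text{with}\quad \xi_i\in V^{T_i(y)},\quad \|\xi_i\|\leq q!\,\|f\|.
\]
\end{lemma}

\begin{proof}
Let $T(y)$ consist of the elements of $\Gamma$ of the form $1+\sum_ix_i\varphi_i$ with all $\varphi_i\in\{x_0,\ldots,x_q\}^\perp$. This is an abelian group, and $T(\gamma y)=\gamma T(y)\gamma^{-1}$. Since $\Gamma$ acts freely on non-empty tuples in $Y$, we can choose $T(y)$-invariant means $\mu_y$ on $Z$ with $\mu_{\gamma y}=\gamma\mu_y$. Define
\[
\Phi f(y)=\sum_\pi\sgn(\pi)\,f(\mu_{y^{\pi,0}},\ldots,\mu_{y^{\pi,q}}).
\]
This is an equivariant chain map by \eqref{sd}. If $\pi(0)=i$, then $T_i(y)\subset T(y^{\pi,j})$ for every $j$. So $T_i(y)$ preserves all the means in the term indexed by $\pi$, and it fixes that term when $f$ is invariant. Let $\xi_i$ be the sum of these $q!$ terms.
\end{proof}

The next lemma is a form of the double ergodicity of Burger--Monod \cite{bm} and Kaimanovich \cite{ka}. It will be important that $\lambda$ is a scalar functional which does not depend on $F$.

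\begin{lemma}\label{plane}
Let $\Lambda$ be a group with a unitary representation $V$, let $X$ be a $\Lambda$-set, and let $v,w\in X$. Suppose that $v$ and $w$ are fixed by countable abelian subgroups $T$ and $T'$ respectively, with $V^T=V^{T'}=0$. Then there is a functional $\lambda\in l^\infty(X^3)^*$ of norm at most $7$ such that
\[
F(v,w)=\lambda(\delta F)
\]
for every $F\in C^1(X;V)^\Lambda$ with $F(v,v)=0$.
\end{lemma}

\begin{proof}
We may assume that $\Lambda$ is generated by $T$ and $T'$. Let $h_1,h_2,\ldots$ be independent random elements of $\Lambda$ with a common law $\mu$ of full support, and put $g_k=h_1\cdots h_k$. Let $m$ be the mean on $X^2$ obtained as the limit, along a free ultrafilter in $N$, of the laws of
\[
(a,b)=(g_{k-1}^{-1}v,\ h_{k+1}\cdots h_Nv),\qquad k\text{ uniform in }\{1,\ldots,N\}.
\]

Fix $h\in\Lambda$ and $\xi\in V$. The function $\omega=1_{\{h\}}/\mu(h)-1_{\{1\}}/\mu(1)$ is bounded and has $\mu$-average zero. Hence the random vectors $\omega(h_k)g_{k-1}\xi$ are pairwise orthogonal in mean square, and their average over $k\leq N$ tends to zero in mean square. Since $F$ is bounded,
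\[
\frac1N\sum_{k=1}^N\Ex\bigl[\omega(h_k)\langle g_{k-1}^{-1}F(v,g_Nv),\xi\rangle\bigr]\longrightarrow0 .
\]
We have $g_{k-1}^{-1}F(v,g_Nv)=F(a,h_kb)$, and $h_k$ is independent of $(a,b)$ for fixed $k$. Therefore
\[
\int\bigl(F(a,hb)-F(a,b)\bigr)\,dm=0 .
\]
Put $u=\int F(v,b)\,dm$. Expanding $F(a,hb)$ through the points $v$ and $hv$, and $F(a,b)$ through $v$, we obtain
\begin{equation}\label{Lh}
F(v,hv)+hu-u=L_h:=\int\bigl(\delta F(a,v,hb)+\delta F(v,hv,hb)-\delta F(a,v,b)\bigr)\,dm .
\end{equation}

Let $m_T$ and $m_{T'}$ be invariant means on $T$ and $T'$. The integral of $t\mapsto t\eta$ against either of them is zero for every $\eta\in V$. For $t\in T$, equation \eqref{Lh} reads $tu-u=L_t$, so that $u=-\int L_t\,dm_T$. For $t\in T'$ we have
\[
F(v,w)=\delta F(v,w,tv)+F(v,tv)-tF(w,v).
\]
Substituting \eqref{Lh} and integrating over $T'$ gives
\[
F(v,w)=\int\bigl(\delta F(v,w,tv)+L_t\bigr)\,dm_{T'}-\int L_t\,dm_T .
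\]
The right side is the value on $\delta F$ of a functional of norm at most $1+3+3$.
\end{proof}

\section{Representations of elementary groups}\label{sec}

Let $\St_n(R)$ denote the Steinberg group. We use the following known facts.

\begin{lemma}\label{facts}
Let $R$ be a commutative ring and $n\geq3$.
\begin{enumerate}
\item[(i)] \textup{(Suslin \cite{su})} The group $E_n(R)$ is perfect and is normal in $\GL_n(R)$. If $\varphi x=0$ and $a$ is an entry of the column $x$, then $1+ax\varphi\in E_n(R)$.
\item[(ii)] \textup{(van der Kallen \cite{vdk})} If $n\geq4$, the kernel $K_2(n,R)$ of $\St_n(R)\to E_n(R)$ is central.
\item[(iii)] \textup{(Gaussian elimination)} There are index pairs $(i_1,j_1),\ldots,(i_L,j_L)$, depending only on $n$, such that over any finite commutative ring $B$ every element of $\SL_n(B)$ has the form $e_{i_1j_1}(b_1)\cdots e_{i_Lj_L}(b_L)$.
\item[(iv)] \textup{(Shalom--Vaserstein; see \cite{ej})} If $R$ is finitely generated, $E_n(R)$ has property $(\mathrm T)$.
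\item[(v)] \textup{(Bekka \cite{be90}, Bekka--Valette \cite{bv})} Let $V$ be a unitary representation of a group with property $(\mathrm T)$. If $B(V)$ has a conjugation-invariant state, then $V$ has a non-zero finite-dimensional subrepresentation.
\end{enumerate}
\end{lemma}

In the rest of this section $R$ is finitely generated, hence countable and noetherian, and $n\geq4$. We put $G=E_n(R)$ and fix a unitary representation $V$ of $G$. Let $\fp$ be a prime ideal, $S=R\setminus\fp$, and $\kappa$ the field of fractions of $R/\fp$.

\begin{definition}
An $R$-module $M$ of $n\times n$ matrices is \emph{admissible} if $M\cdot M=0$ and $M$ is generated by finitely many matrices $x\varphi$ with $\varphi x=0$ and $x\notin\fp R^n$. By Lemma \ref{facts}(i), $1+sM$ is then a subgroup of $G$ for some $s\in S$. We denote by $p(M)$ the supremum of the projections $P_{1+sM}$ over all such $s$.
\end{definition}

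The projections $P_{1+sM}$ increase when $s$ is replaced by a multiple. So for admissible $M$ and $M'$ we have:
\begin{enumerate}
\item[(P1)] if $sM\subset M'$ for some $s\in S$, then $p(M')\leq p(M)$;
\item[(P2)] if $M+M'$ is admissible, then $p(M)p(M')=p(M')p(M)=p(M+M')$.
\end{enumerate}
Put $p_x=p(x\{x\}^\perp)$ for $x\notin\fp R^n$, and $p_x=1$ otherwise. Then $p_{gx}=gp_xg^{-1}$ for $g\in G$. Define
\[
V_\fp=\bigcap_{k=1}^np_{e_k}V=\bigcap_{i\neq j}p(Re_ie_j^*)V .
\]

\begin{lemma}\label{inv}
The subspace $V_\fp$ is $G$-invariant.
\end{lemma}

\begin{proof}
A vector $\xi$ lies in $V_\fp$ if and only if, for every $\varepsilon>0$, there is $s\in S$ such that all $e_{ij}(sr)$ with $r\in R$ move $\xi$ by at most $\varepsilon$. Let $g$ be an elementary matrix. By the Steinberg relations, $g^{-1}e_{ij}(s^2r)g$ is a product of at most eight matrices $e_{kl}(sr')$. Here, when $g\in e_{ji}(R)$, we first write $e_{ij}(s^2r)=[e_{im}(s),e_{mj}(sr)]$. Hence $g\xi\in V_\fp$ whenever $\xi\in V_\fp$.
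\end{proof}

All random variables below take finitely many values. We shall use the following observation. Let $Q$ be a random member of a commuting family of projections, and let $p$ be a projection commuting with this family. Suppose that $m$ independent copies of $Q$ satisfy $Q_1\cdots Q_m\leq p$ with probability at least $1-\varepsilon$. Then $((1-p)\Ex Q)^m\leq\varepsilon$, and therefore
\begin{equation}\label{rand}
\Ex Q\leq p+\varepsilon^{1/m}.
\end{equation}
We call a random vector in $R^n$ \emph{$\varepsilon$-spread} if its image in $\kappa^n$ lies in any given hyperplane with probability at most $\varepsilon$.

\begin{lemma}\label{spread}
Let $x\notin\fp R^n$, and let $u_1,\ldots,u_k$ be independent $\varepsilon$-spread random vectors with $k\leq n-2$. Then
\[
\Ex\,p\bigl(x\{x,u_1,\ldots,u_k\}^\perp\bigr)\leq p_x+(n^2\varepsilon)^{1/(n-1)} .
\]
\end{lemma}

\begin{proof}
By (P2), these projections commute with each other and with $p_x$. Take $n-1$ independent copies of the family $(x,u_1,\ldots,u_k)$. Let $J_l\subset\kappa^n$ be the intersection of the spans of the first $l$ copies, with $J_0=\kappa^n$. Given these copies, choose $v\in\kappa^n\setminus\kappa x$, taking it in $J_l$ if $J_l\neq\kappa x$. Since $k+2\leq n$, the next copy together with $v$ is linearly independent in $\kappa^n$ with probability at least $1-k\varepsilon$. So with probability at least $1-n^2\varepsilon$, each copy is linearly independent in $\kappa^n$ and $J_{n-1}=\kappa x$.

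Assume that this happens. The annihilator of each copy localizes at $\fp$ to a direct summand of the module of rows. The reductions of these summands span the annihilator of $x$ over $\kappa$. By Nakayama's lemma, the sum of the $n-1$ annihilators contains $s\{x\}^\perp$ for some $s\in S$. By (P1) and (P2), the product of the $n-1$ projections is then $p_x$. Now apply \eqref{rand}.
\end{proof}

\begin{proposition}\label{generic}
Let $\nu_N$ be finitely supported probability measures on $R$ such that $\varepsilon_N=\max_a\nu_N(a+\fp)$ tends to $0$. Fix $q\leq n-2$ and $g_0,\ldots,g_q\in G$. Let $z_0,\ldots,z_q$ be random vectors all of whose entries are independent with law $\nu_N$. Put $x_j=g_jz_j$ and $T_i=G\cap(1+x_i\{x_0,\ldots,x_q\}^\perp)$. Then for every $i$ and every $\xi\in V_\fp^\perp$,
\[
\lim_{N\to\infty}\Ex\|P_{T_i}\xi\|^2=0 .
\]
\end{proposition}

\begin{proof}
The vectors $z_j$ and $x_j$ are $\varepsilon_N$-spread. Write $o(1)$ for a scalar tending to zero with $\varepsilon_N$. If $x_i\notin\fp R^n$, then $P_{T_i}\leq p(x_i\{x_0,\ldots,x_q\}^\perp)$. Conditioning on $x_i$, Lemma \ref{spread} gives
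\[
\Ex P_{T_i}\leq\Ex p_{x_i}+o(1)=g_i(\Ex p_z)g_i^{-1}+o(1),
\]
where $z=z_i$. By Lemma \ref{inv}, it suffices to show that $\langle(\Ex p_z)\xi,\xi\rangle\to0$ for $\xi\in V_\fp^\perp$.

Fix $k$ and write $z=w+re_k$, where the $k$-th entry of $w$ is zero. With probability at least $1-\varepsilon_N$ we have $w\notin\fp R^n$. Condition on such a $w$, and put $A=\{e_k,w\}^\perp=\{e_k,z\}^\perp$. Then $p_z\leq p(zA)$. The modules $zA$ and $e_kA$ lie in the admissible module $wA+e_kA$, so their projections commute as $r$ varies.

Let $z'=w+r'e_k$ with $r-r'\notin\fp$. Then $(r-r')e_kA\subset zA+z'A$, and hence $p(zA)p(z'A)\leq p(e_kA)$. By \eqref{rand}, the conditional expectation of $p_z$ is at most $p(e_kA)+\varepsilon_N^{1/2}$. Averaging over $w$ and applying Lemma \ref{spread} once more, we obtain
\[
\Ex p_z\leq\Ex\,p\bigl(e_k\{e_k,z\}^\perp\bigr)+o(1)\leq p_{e_k}+o(1).
\]
Thus every weak limit point $P$ of the operators $\Ex p_z$ satisfies $0\leq P\leq p_{e_k}$ for all $k$. Such a $P$ has range in $V_\fp$ and vanishes on $V_\fp^\perp$.
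\end{proof}

Let $V_{\mathrm{fin}}$ be the intersection of the subspaces $V_\fp$ over all primes $\fp$ with $R/\fp$ infinite. If there is no such prime, then $V_{\mathrm{fin}}=V$.

\begin{definition}
A finite-dimensional representation of $G$ has \emph{finite level} if there is an ideal $I$ of finite index such that all $e_{ij}(r)$ with $r\in I$ act trivially.
\end{definition}

In this case the image of $G$ is a quotient of $\St_n(R/I)$. By Lemma \ref{facts} it is a perfect group whose center has finite index. So it is finite by Schur's theorem.

\begin{proposition}\label{finite}
The subspace $V_{\mathrm{fin}}$ is the closed span of its subrepresentations of finite level.
\end{proposition}

\begin{proof}
It suffices to find a non-zero subrepresentation of finite level in any non-zero subrepresentation $V'$ of $V_{\mathrm{fin}}$. For a character $\chi$ of the additive group of $R$, consider the ideal $I_\chi=\{r\mid\chi(rR)=1\}$. For the representation $r\mapsto e_{ij}(r)$, the operator $p(Re_ie_j^*)$ is the spectral projection of the set $\{\chi\mid I_\chi\not\subset\fp\}$. There are only countably many primes. Hence the spectral measure on $V'$ is carried by characters $\chi$ for which $I_\chi$ lies in no prime with infinite quotient. For such $\chi$ the noetherian ring $R/I_\chi$ is finite. Therefore
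\begin{equation}\label{dense}
\bigcup_{[R:I]<\infty}(V')^{e_{ij}(I)}\quad\text{is dense in }V' .
\end{equation}

It follows that $r\mapsto e_{ij}(r)$ extends to a strongly continuous representation of the profinite completion $\widehat R$ on $V'$. The Steinberg relations persist by continuity, so $\St_n(\widehat R)$ acts on $V'$. Averaging over the central subgroup $K_2(n,\widehat R)$ with an invariant mean gives a positive unital equivariant map from $B(V')$ to the commutant $\mathcal N$ of this subgroup.

By Lemma \ref{facts}(iii) and compactness, the product map $\widehat R^{\,L}\to\SL_n(\widehat R)$ is onto. So it is a quotient map of compact spaces, and $E_n(\widehat R)=\SL_n(\widehat R)$. Consequently the compact group $\SL_n(\widehat R)$ acts on $\mathcal N$ by conjugation, with strongly continuous orbit maps. Averaging with Haar measure and then applying any state, we get a $G$-invariant state on $B(V')$. By Lemma \ref{facts}(iv) and (v), $V'$ has a non-zero finite-dimensional subrepresentation. It has finite level by \eqref{dense}.
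\end{proof}

\section{Proofs}

In the next two lemmas we keep the notation of Section \ref{sec} and assume that $q\leq n-2$.

\begin{lemma}\label{partA}
Every invariant cocycle $c\in C^q(G;V_{\mathrm{fin}}^\perp)$ has an invariant primitive of norm at most $C_q\|c\|$.
\end{lemma}

\begin{proof}
Enumerate the primes with infinite quotient as $\fp_1,\fp_2,\ldots$. For each $l\leq N$ choose $N$ elements of $R$ that are distinct modulo $\fp_l$. Let $\nu_N$ be the convolution of the uniform measures on these sets. Then $\nu_N(a+\fp_l)\leq1/N$ for all $a$ and all $l\leq N$.

Apply Lemma \ref{subdiv} with $Z=G$, $Y=G\times R^n$ and $x(g,z)=gz$, where $G$ acts on the first factor of $Y$. Define
\[
\Psi_Nf(g_0,\ldots,g_j)=\Ex\,\Phi f((g_0,z_0),\ldots,(g_j,z_j)),
\]
where all entries of the $z_i$ are independent with law $\nu_N$. This is an equivariant chain map. For $\xi\in V_{\fp_l}^\perp$, Lemma \ref{subdiv} and Proposition \ref{generic} give
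\[
|\langle\Psi_Nc(g_0,\ldots,g_q),\xi\rangle|\leq q!\,\|c\|\sum_i\Ex\|P_{T_i}\xi\|\longrightarrow0 .
\]
The subspaces $V_{\fp_l}^\perp$ span a dense subspace of $V_{\mathrm{fin}}^\perp$, so $\Psi_Nc\to0$ pointwise weakly. By Lemma \ref{htpy}, $c-\Psi_Nc=\delta b_N$ with $b_N$ invariant and $\|b_N\|\leq C_q\|c\|$. A weak limit of the $b_N$ is the required primitive.
\end{proof}

\begin{lemma}\label{partB}
Let $W$ be a representation of finite level with $W^G=0$. Every invariant cocycle $c\in C^q(G;W)$ has an invariant primitive of norm at most $2^{n+4}L^2C_q\|c\|$.
\end{lemma}

\begin{proof}
Let $I$ be an ideal as in the definition of finite level. Let $N$ be the group of elements of $G$ which act trivially on $W$ and are congruent to $1$ modulo $I$. It is normal of finite index. Let $U$ be the abelian group generated by the $e_{jn}(R)$ with $j<n$, and put $\Gamma=UN$. The image of $\Gamma$ in the unitary group of $W$ is abelian.

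For a non-empty set $J\subset\{1,\ldots,n-1\}$, let $W_J$ be the sum of the eigenspaces of $U$ whose characters are non-trivial on $e_{jn}(R)$ exactly for $j\in J$. These subspaces are $\Gamma$-invariant, and their orthogonal sum is $(1-P_U)W$.

\emph{Step 1: primitives for $\Gamma$.} Fix $J$ and $j_0\in J$. For $1\leq j<n$, put $z_j=e_j$ if $j\in J$ and $z_j=e_j+e_{j_0}$ otherwise. Then the group $1+Rz_je_n^*$ fixes no non-zero vector of $W_J$. Moreover $z_j=g_Je_j$ for some $g_J\in G$ fixing $e_n$ and $e_n^*$. Put $z_j=0$ for $j\geq n$.

Choose a $\Gamma$-equivariant map $\rho:G\to\Gamma$. Apply Lemma \ref{subdiv} to the group $\Gamma$ and the representation $W_J$, with
\[
Z=G,\qquad Y=G\times\{1,2,\ldots\},\qquad x(g,j)=\rho(g)z_j .
\]
Consider a tuple $y\in Y^{q+1}$ whose second coordinates are $1,\ldots,q+1$. Its vectors are $x_i=\gamma_iz_{i+1}$ with $\gamma_i\in\Gamma$, so $x_i\equiv z_{i+1}$ modulo $I$. The row
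\[
\varphi=\det(x_0,\ldots,x_q,z_{q+2},\ldots,z_{n-1},\,\cdot\,)
\]
annihilates every $x_i$ and is congruent to $e_n^*$ modulo $I$. Hence $\psi=\varphi\gamma_i-e_n^*$ annihilates $z_{i+1}$ and has entries in $I$. For $r\in R$,
\[
1+rx_i\varphi=\gamma_i\,(1+rz_{i+1}e_n^*)(1+rz_{i+1}\psi)\,\gamma_i^{-1}.
\]
The factor $1+rz_{i+1}\psi$ is conjugate by $g_J$ to a product of matrices $e_{i+1,k}(a)$ with $a\in I$, so it lies in $N$. Thus $1+rx_i\varphi$ belongs to $T_i(y)$ and acts on $W$ as $1+rz_{i+1}e_n^*$. It follows that $T_i(y)$ fixes no non-zero vector of $W_J$. Therefore $\Phi f(y)=0$ for every $\Gamma$-invariant $f$.

Define $\Psi$ on $C^\bullet(G;W_J)$ by
\[
\Psi f(g_0,\ldots,g_j)=\sum_\pi\sgn(\pi)\,\Phi f\bigl((g_{\pi,0},1),\ldots,(g_{\pi,j},j+1)\bigr),
\]
where $g_{\pi,l}$ is the first entry of the subsequence $g^{\pi,l}$. By \eqref{sd}, this is a $\Gamma$-equivariant chain map. It annihilates the $\Gamma$-invariant cochains of degree $q$. Applying Lemma \ref{htpy} for each $J$, we find a $\Gamma$-invariant cochain $b$ with
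\[
\delta b=(1-P_U)c,\qquad\|b\|\leq2^nC_q\|c\| .
\]

\emph{Step 2: transfer to $G$.} Let $b'$ be the average of $gb$ over $g\in G/\Gamma$. It is $G$-invariant and $\delta b'=\Delta c$, where $\Delta$ is the average of the operators $g(1-P_U)g^{-1}$. The operator $\Delta$ commutes with $G$. On an irreducible subrepresentation $W_0$ of dimension $d$, it is the scalar $\theta=1-\dim(W_0^U)/d$. We have $d\geq2$, because $G$ is perfect and $W^G=0$.

Each elementary matrix is conjugate in $G$ to an element of $U$. So it acts on $W_0$ within $2\sqrt\theta$ of the identity in the normalized Hilbert--Schmidt norm. By Lemma \ref{facts}(ii) and (iii) for $R/I$, each $g\in G$ acts on $W_0$ as a scalar of modulus one times a product of $L$ elementary matrices. Hence
\[
|\mathrm{Tr}(g)|/d\geq1-2L\sqrt\theta\qquad\text{for all } g\in G.
\]
By Schur orthogonality, the average of $|\mathrm{Tr}(g)|^2/d^2$ over the finite image of $G$ is $1/d^2\leq1/4$. This forces $\theta\geq1/(16L^2)$. So $\|\Delta^{-1}\|\leq16L^2$, and $\Delta^{-1}b'$ is the required primitive.
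\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Degree $0$ is the hypothesis. In degree $1$, bounded cohomology with unitary coefficients always vanishes, since an affine isometric action on a Hilbert space with bounded orbits has a fixed point. So we may assume that $n\geq4$. Let $c$ be an invariant cocycle of degree $q\leq n-2$.

Suppose first that $R$ is finitely generated. Lemma \ref{partA} applies to the component of $c$ in $V_{\mathrm{fin}}^\perp$. By Proposition \ref{finite}, the subrepresentations $W\subset V_{\mathrm{fin}}$ of finite level form a directed family with dense union. Apply Lemma \ref{partB} to the component of $c$ in each $W$, and take a weak limit of the primitives. Adding the two parts, we see that $c$ has an invariant primitive of norm at most $C\|c\|$, where $C$ depends only on $n$.

In general, $E_n(R)$ is the directed union of the groups $G_\alpha=E_n(R_\alpha)$, where $R_\alpha$ runs over the finitely generated subrings. The projections $P_{G_\alpha}$ decrease strongly to $0$. By the first case, the restriction of $(1-P_{G_\alpha})c$ to $G_\alpha$ has a $G_\alpha$-invariant primitive $b_\alpha$ of norm at most $C\|c\|$. Take the pointwise weak limit of the $b_\alpha$ along a cofinal ultrafilter. It is a bounded $E_n(R)$-invariant primitive of $c$.
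\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Put $G=E_n(R)$. In (i), $G$ is normal in $\Gamma$ by Lemma \ref{facts}(i). The complex $C^\bullet(\Gamma;V)^G$ computes $H^\bullet_b(G;V)$, as one sees from a $G$-equivariant retraction $\Gamma\to G$ and Lemma \ref{htpy}. By Theorem \ref{main} and the open mapping theorem, it is uniformly exact in degrees at most $n-2$. Now apply Lemma \ref{stab} to $X=\Gamma/G$. All stabilizers equal $G$, and $C^p(X;V)^\Gamma=0$ because $V^G=0$.

For (ii), Shapiro's lemma (cf.\ \cite{mobook}, Section 10.1) identifies $H^q_b(\Gamma;\mathbb{C})$ with $H^q_b(G;\mathbb{C}[G/\Gamma])$. Under this identification, restriction is induced by the inclusion of the constants. Their orthogonal complement has no non-zero invariant vector, so Theorem \ref{main} applies to it. The real case follows.
\end{proof}

We turn to Theorem \ref{main2}. Let $E$ be a vector space of finite dimension $n$ over a field $K$, and put $X=E\setminus\{0\}$.

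\begin{definition}
A subgroup $\Gamma\leq\GL(E)$ is \emph{rich} if $\Gamma\cap(1+Kx\varphi)$ is infinite for all non-zero $x\in E$ and $\varphi\in E^*$ with $\varphi x=0$.
\end{definition}

For a splitting $E=E'\oplus E''$, let $\Gamma(E',E'')$ be the group of elements of $\Gamma$ which preserve $E'$ and fix $E''$ pointwise. If $\Gamma$ is rich, then $\Gamma(E',E'')$ is a rich subgroup of $\GL(E')$. The restriction of a mixing representation to a subgroup is mixing. The only consequence of mixing that we use is that no infinite subgroup fixes a non-zero vector.

Denote by $D^j(E)\subset C^{n-1+j}(X;V)$ the space of cochains that vanish on all tuples which do not span $E$. These spaces form a subcomplex, and $D^j(E)=0$ for $j<0$. Let $f\in D^j(E)$ and $v\in X$. For a hyperplane $H$ not containing $v$, let $f_{v,H}\in D^j(H)$ be the restriction of $f(v,\cdot)$ to tuples in $H$. If $f$ is a cocycle, so is $f_{v,H}$. The following is a cochain version of Reeder's decomposition of the Steinberg module \cite{re}.

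\begin{lemma}\label{link}
Let $\Lambda\leq\Gamma$ fix $v$, and let $f\in D^j(E)$ be a $\Lambda$-invariant cocycle. Suppose that each $f_{v,H}$ has a primitive in $D^{j-1}(H)$ which has norm at most $a$ and is invariant under the setwise stabilizer of $H$ in $\Lambda$. Then $f$ has a $\Lambda$-invariant primitive in $D^{j-1}(E)$ of norm at most $\|f\|+(n+j)a$.
\end{lemma}

\begin{proof}
By choosing primitives on orbit representatives, we get a $\Lambda$-equivariant family of primitives $b_H$. Put $\tilde b(\tau)=b_H(\tau)$ if $\tau$ spans a hyperplane $H$ not containing $v$, and $\tilde b(\tau)=0$ otherwise. The cochain $b=f(v,\cdot)-\delta\tilde b$ is $\Lambda$-invariant, satisfies $\delta b=f$, and has the stated norm.

It remains to check that $b(\tau)=0$ when $\tau$ does not span $E$. If $\tau$ spans a hyperplane $H$ not containing $v$, then $f(v,\tau)=\delta b_H(\tau)=\delta\tilde b(\tau)$. Otherwise $(v,\tau)$ does not span $E$, and both $f(v,\tau)$ and $\delta\tilde b(\tau)$ are zero.
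\end{proof}

\begin{lemma}\label{two}
Let $\Gamma$ be rich and $V$ mixing. Let $E=\Pi\oplus E'$, where $\Pi$ is a plane with basis $v,w$. For every cocycle $f\in D^j(E)^\Gamma$, the restriction of $f(v,w,\cdot)$ to tuples in $E'$ has a $\Gamma(E',\Pi)$-invariant primitive in $D^{j-1}(E')$ of norm at most $7\|f\|$. In particular, $f=0$ if $j=0$.
\end{lemma}

\begin{proof}
The group $\Lambda=\Gamma(\Pi,E')$ is rich in $\GL(\Pi)$. So it contains countably infinite groups of transvections $T$ and $T'$ fixing $v$ and $w$ respectively. Let $\lambda$ be given by Lemma \ref{plane} for the $\Lambda$-set $\Pi\setminus\{0\}$. For a tuple $\tau$ in $E'$, define
\[
b(\tau)=\lambda\bigl(f(\cdot,\cdot,\cdot,\tau)\bigr),
\]
where the first three arguments range over $\Pi\setminus\{0\}$. Then $b\in D^{j-1}(E')$ and $\|b\|\leq7\|f\|$. It is invariant under $\Gamma(E',\Pi)$, because this group fixes $\Pi$ pointwise.

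Now let $\tau$ be a tuple in $E'$ of length $n-2+j$, and put $F_\tau(y,y')=f(y,y',\tau)$ for $y,y'\in\Pi\setminus\{0\}$. This cochain is $\Lambda$-invariant and $F_\tau(v,v)=0$. Write $\tau_i$ for $\tau$ with its $i$-th entry removed, counting from $0$. Since $\delta f=0$,
\[
\delta F_\tau(y,y',y'')=\sum_i(-1)^if(y,y',y'',\tau_i).
\]
Applying $\lambda$ gives $f(v,w,\tau)=\delta b(\tau)$. If $j=0$, then $b=0$, and every spanning $n$-tuple has the form $(v,w,\tau)$ for some such splitting.
\end{proof}

\begin{proposition}\label{exact}
Let $j\geq0$ and $n\geq3j+2$. The complexes $D^\bullet(E)^\Gamma$, where $\dim E=n$, $\Gamma$ is rich and $V$ is mixing, are uniformly exact in degree $j$.
\end{proposition}

\begin{proof}
We use induction on $j$. The case $j=0$ is contained in Lemma \ref{two}. Let $j\geq1$. All constants below depend only on the dimensions involved.

\emph{Step 1.} Let $\sigma$ be a tuple of $k$ vectors of $E$, possibly zero. Let $i<j$ and $\dim E-k\geq3i+2$. We claim that the complexes $D^\bullet(E)^{\Gamma_\sigma}$ are uniformly exact in degree $i$.

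If all entries of $\sigma$ are zero, this is the induction hypothesis. Otherwise, let $v$ be a non-zero entry and $H$ a hyperplane not containing $v$. The setwise stabilizer of $H$ in $\Gamma_\sigma$ is $\Gamma(H,Kv)_{\sigma'}$, where $\sigma'$ consists of the projections to $H$ along $v$ of the other $k-1$ entries. The claim follows from Lemma \ref{link} by induction on $k$.

\emph{Step 2.} Let $\dim E\geq3j+1$, and let $f\in D^j(E)^\Gamma$ be a cocycle. Suppose that for each $v\in X$, it has a $\Gamma_v$-invariant primitive in $D^{j-1}(E)$ of norm at most $a$. We claim that it has a $\Gamma$-invariant one of norm at most $Ca$.

Put $A^{p,i}=C^p(X;D^i(E))^\Gamma$ for $p\geq-1$. Let $\partial$ be the differential in $p$, which commutes with $\delta$. The formula
\[
(\eta\alpha)(v_0,\ldots,v_{p-1})(\tau)=\alpha(x,v_0,\ldots,v_{p-1})(\tau),\qquad x\text{ the first entry of }\tau,
\]
defines a map $\eta$ of norm at most one with $\partial\eta+\eta\partial=\mathrm{id}$. For $1\leq p\leq j$, we have
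\[
\dim E-(p+1)\geq3j-p\geq3(j-p)+2 .
\]
So by Step 1, the column $A^{p,\bullet}$ is uniformly exact in degree $j-p$.

The hypothesis gives $\alpha_0\in A^{0,j-1}$ with $\delta\alpha_0=\partial f$. For $p=1,\ldots,j$ in turn, the element $\partial\alpha_{p-1}$ is $\delta$-closed, so we may choose $\alpha_p\in A^{p,j-1-p}$ with $\delta\alpha_p=\partial\alpha_{p-1}$. Note that $\alpha_j=0$, since $D^{-1}(E)=0$. Now go back down. If $p\geq1$ and $\partial\alpha_p=0$, replace $\alpha_{p-1}$ by $\alpha_{p-1}-\delta\eta\alpha_p$. This leaves $\delta\alpha_{p-1}$ unchanged and makes $\partial\alpha_{p-1}=0$. In the end $\partial\alpha_0=0$, and $\eta\alpha_0\in D^{j-1}(E)^\Gamma$ is a primitive of $f$. Each step multiplies the norms by a bounded factor.

\emph{Step 3.} Let $\dim E=n\geq3j+2$, and let $f\in D^j(E)^\Gamma$ be a cocycle of norm one. Fix $v\in X$ and a hyperplane $H$ not containing $v$, and put $\Gamma'=\Gamma(H,Kv)$. Let $w\in H$ be non-zero. For a hyperplane $E'$ of $H$ not containing $w$, the setwise stabilizer of $E'$ in $\Gamma'_w$ is $\Gamma(E',Kv+Kw)$. So by Lemmas \ref{two} and \ref{link}, the cocycle $f_{v,H}$ has a $\Gamma'_w$-invariant primitive of uniformly bounded norm.

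Since $\dim H\geq3j+1$, Step 2 gives a $\Gamma'$-invariant primitive of $f_{v,H}$. Lemma \ref{link} then gives a $\Gamma_v$-invariant primitive of $f$. Finally, Step 2 applied to $E$ gives a $\Gamma$-invariant primitive of $f$. All of these have uniformly bounded norm.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Put $E=K^n$. Given non-zero $x$ and $\varphi$ with $\varphi x=0$, we may scale them to have entries in $R$. If $a$ is a non-zero entry of $x$, then $1+Rax\varphi$ is an infinite subgroup of $E_n(R)$ by Lemma \ref{facts}(i). Hence $\Gamma$ is rich.

We check the hypothesis of Lemma \ref{stab} for $X=E\setminus\{0\}$. If a tuple $\sigma$ spans $E$, then $\Gamma_\sigma$ is trivial and $C^\bullet(\Gamma;V)$ is contracted by a cone. Suppose that $\sigma$ spans a proper subspace $W$. Then
\[
T=\Gamma\cap\bigl(1+\mathrm{Hom}(E/W,W)\bigr)
\]
is an infinite abelian normal subgroup of $\Gamma_\sigma$, and $V^T=0$. By normality, we can choose $T$-invariant means $\mu_g$ on $\Gamma$, for $g\in\Gamma$, with $\mu_{\gamma g}=\gamma\mu_g$ for all $\gamma\in\Gamma_\sigma$. The chain map
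\[
\Psi f(g_0,\ldots,g_i)=f(\mu_{g_0},\ldots,\mu_{g_i})
\]
sends $\Gamma_\sigma$-invariant cochains to cochains with values in $V^T=0$. By Lemma \ref{htpy}, the complexes $C^\bullet(\Gamma;V)^{\Gamma_\sigma}$ are uniformly exact in each positive degree.

Thus $H^q_b(\Gamma;V)$ is the $q$-th cohomology of $C^\bullet(X;V)^\Gamma$. An invariant cochain vanishes on each tuple that does not span $E$, since its value there lies in $V^T$. So $C^q(X;V)^\Gamma=D^{q-n+1}(E)^\Gamma$. This space is zero for $q\leq n-2$. By Proposition \ref{exact}, the cohomology also vanishes when $q\geq n-1$ and $n\geq3(q-n+1)+2$. The last inequality is $q\leq(4n-5)/3$.
\end{proof}

\begin{remark}
We do not know whether the range of Theorem \ref{main2} holds for all representations without invariant vectors. Nor do we know whether Monod's range $q\leq2n-3$ holds for $\SL_n(\mathbb{Z}[x])$ with coefficients in the regular representation. The first case left open is $n=q=3$.
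\end{remark}

\end{document}
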